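\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\NN{\mathbb N}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\M{\mathbb M}
\newcommand\bA{\mathbb A}
\newcommand\bH{\mathbb H}
\newcommand\cC{\mathcal C}
\newcommand\cH{\mathcal H}
\newcommand\cO{\mathcal O}
\newcommand\Sh{\mathrm{Sh}}
\newcommand\bm{\mathbf m}
\newcommand\eps{\varepsilon}
\newcommand\cc{\curvearrowright}

\begin{document}
\title{Ergodic theorems for orbit balls in negatively curved spaces and in Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
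We prove the maximal inequality and the pointwise ergodic theorem in $L^p$, $p>1$, for the uniform averages on the balls $\{g: d(o,go)\le r\}$ of a discrete group of isometries, in all of its probability preserving actions. The result holds for groups acting on $CAT(-1)$ spaces with finite Bowen--Margulis measure and non-arithmetic length spectrum, for fundamental groups of closed rank one manifolds, and for mapping class groups with the Teichm\"uller metric. These are cases of a single theorem on actions with a contracting element. No spectral gap or mixing hypothesis is imposed on the probability preserving action.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Basic definitions}

Let $\Gamma\cc(X,m)$ be a probability-measure-preserving (pmp) action of a countable group. A function $\zeta\in\ell^1(\Gamma)$ acts on functions on $X$ by
$$\zeta f(x)=\sum_{g\in\Gamma}\zeta(g)f(g^{-1}x),$$
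so that $(\zeta*\zeta')f=\zeta(\zeta'f)$. It acts in the same way in any unitary representation. For a family $\{\zeta_r\}$ of probability measures put $\M_\zeta f=\sup_r\zeta_r|f|$. Each of the following properties is required to hold in every pmp action.
\begin{itemize}
\item The {\em strong $L^p$ maximal inequality} is the bound $\|\M_\zeta f\|_p\le C_p\|f\|_p$.
\item The {\em weak $L\log L$ maximal inequality} is the bound $m\{\M_\zeta f>\eta\}\le C\|f\|_{L\log L}/\eta$.
\item The family is {\em pointwise ergodic} in a space of functions if $\zeta_rf\to\E[f|\Gamma]$ a.e.\ as $r\to\infty$ for each $f$ in the space. Here $\E[f|\Gamma]$ is the conditional expectation on the invariant sets.
\end{itemize}

Now let $\Gamma$ act by isometries on a geodesic metric space $(Z,d)$ with base point $o$. Write $|g|=d(o,go)$ and $B_r=\{g\in\Gamma:|g|\le r\}$. The action is {\em proper} if every $B_r$ is finite. We denote by $\beta_r$ the uniform probability measure on $B_r$, and by $\sigma_{r,a}$ the uniform probability measure on the shell $B_{r+a}\setminus B_{r-a}$, when the shell is nonempty.

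The action has {\em purely exponential growth} if for some $h,C>0$
\begin{equation}\label{eq:growth}
C^{-1}e^{hr}\le|B_r|\le Ce^{hr}\qquad(r\ge0).
\end{equation}
Let $\cO_R$ be the set of $g$ for which some geodesic joins the closed $R$-balls about $o$ and $go$ and has all its interior points at distance more than $R$ from $\Gamma o$. Following Yang \cite{Ya19}, the action is {\em statistically convex-cocompact} (SCC) if, for some $R$, the exponential growth rate of $\cO_R$ is smaller than that of $\Gamma$.

An element $\gamma\in\Gamma$ is {\em contracting} if $n\mapsto\gamma^no$ is a quasi-isometric embedding of $\ZZ$, and there is a constant $C$ such that every geodesic segment at distance at least $C$ from $\langle\gamma\rangle o$ has nearest point projection to $\langle\gamma\rangle o$ of diameter at most $C$. Its translation length is $\ell(\gamma)=\lim|\gamma^n|/n$. For $x\in Z$ let $p(x)$ be the least integer $n$ minimizing $d(x,\gamma^no)$.

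We call a contracting element {\em focusing} if for every $\eps>0$ there is $L$ such that
\begin{equation}\label{eq:focus}
|d(x,y)+d(x',y')-d(x,y')-d(x',y)|\le\eps
\end{equation}
for all $x,x',y,y'\in\Gamma o$ with $p(x),p(x')\le-L$ and $p(y),p(y')\ge L$. In a Gromov hyperbolic space this holds if the Gromov product is continuous at the pair of fixed points of $\gamma$.

\subsection{Statement of main results}

The maximal inequality needs only coarse hypotheses.

\begin{thm}\label{thm:maximal}
Let $\Gamma$ be a group which is not virtually cyclic. Suppose that it acts properly on a geodesic metric space, with a contracting element and with purely exponential growth. Then $\{\beta_r\}$ satisfies the strong $L^p$ maximal inequality for every $p>1$. If the action is SCC, then $\{\beta_r\}$ also satisfies the weak $L\log L$ maximal inequality.
\end{thm}

The main result of the paper is the following ergodic theorem.

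\begin{thm}\label{thm:main}
In the setting of Theorem \ref{thm:maximal}, suppose that the translation lengths of the focusing elements generate a dense subgroup of $\RR$. Let $\zeta_r=\beta_r$, or let $\zeta_r=\sigma_{r,a}$ for any fixed $a>0$. Then:
\begin{enumerate}
\item in every unitary representation of $\Gamma$, the operators $\zeta_r$ converge strongly to the projection onto the invariant vectors;
\item $\{\zeta_r\}$ is pointwise ergodic in $L^p$ for every $p>1$;
\item if the action is SCC, then $\{\zeta_r\}$ is pointwise ergodic in $L\log L$.
\end{enumerate}
\end{thm}

Recall that a length spectrum is {\em non-arithmetic} if it generates a dense subgroup of $\RR$.

\begin{cor}\label{cor:examples}
For every choice of base point, the ball averages and the shell averages of every width are pointwise ergodic in $L^p$, $p>1$, for each of the following:
\begin{enumerate}
\item a non-elementary discrete group of isometries of a proper $CAT(-1)$ space, with finite Bowen--Margulis measure and non-arithmetic length spectrum;
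\item a non-elementary geometrically finite group of isometries of real hyperbolic space;
\item the fundamental group of a closed nonpositively curved rank one manifold of dimension at least two, acting on the universal cover;
\item the mapping class group of a closed orientable surface of genus at least two, acting on Teichm\"uller space with the Teichm\"uller metric;
\item a non-elementary uniformly quasi-geodesic hyperbolic group $(\Gamma,d)$ in the sense of \cite{BN15}, with non-arithmetic length spectrum, whose Gromov product extends continuously to the boundary.
\end{enumerate}
In cases 2--5 they are pointwise ergodic in $L\log L$.
\end{cor}

Case 2 includes the matrix norm balls of every finitely generated non-elementary discrete subgroup of $SL_2(\RR)$, however thin. Case 3 includes all closed manifolds of negative curvature. Case 4 and Goldman's ergodicity theorem \cite{Go97} show that almost every mapping class group orbit in the $SU(2)$ character variety is equidistributed when it is ordered by Teichm\"uller distance. The continuity hypothesis of case 5 holds for Green metrics \cite{NS16}.

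\subsection{Comments on earlier work and on the hypotheses}

The problem of proving ergodic theorems for balls in non-amenable groups is surveyed in \cite{Ne06}. For word metrics, pointwise theorems were proved for free groups by Nevo and Stein \cite{NS94} and Bufetov \cite{Bu02}, for Fuchsian groups by Bufetov, Klimenko and Series \cite{BKS}, and for exponentially mixing actions of hyperbolic groups by Fujiwara and Nevo \cite{FN98}. We are concerned with the real-valued metrics which come from geometry. For lattices in semisimple groups the problem was solved by Gorodnik and Nevo \cite{GN10}. They induce the action to the ambient Lie group. This is not possible in variable curvature or in Teichm\"uller space, and it produces an infinite measure space when the covolume is infinite.

The closest work is that of Bowen and Nevo \cite{BN15}, which is the starting point of this paper. They prove the maximal inequality for balls in uniformly quasi-geodesic hyperbolic groups. When the horofunction and Gromov boundaries coincide, they also construct a pointwise ergodic family of weighted measures supported on sufficiently wide shells. Their theorem leaves open the convergence of the uniform averages, even for a closed surface of variable negative curvature. Theorem \ref{thm:main} establishes this convergence. It also applies to groups which are not hyperbolic and to actions with cusps. To our knowledge even the maximal inequality is new in cases 1--4, apart from the hyperbolic groups of \cite{BN15} and lattices.

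Theorem \ref{thm:main} can also be read as a counting theorem. The asymptotics of $|B_r|$ are due to Margulis for closed negatively curved manifolds, to Roblin \cite{Ro03} for $CAT(-1)$ spaces, to Link \cite{Li20} in rank one, and to Athreya, Bufetov, Eskin and Mirzakhani \cite{ABEM12} for Teichm\"uller space. For an ergodic action and a measurable set $A\subset X$, we obtain the asymptotics of $|\{g\in B_r:g^{-1}x\in A\}|$ for almost every $x$. Case 1 does this under the hypotheses of Roblin's theorem.

The results have the following limits.
\begin{enumerate}
\item The density hypothesis cannot be omitted. The sign character of a free group obstructs convergence for the action on its Cayley tree. Thus Theorem \ref{thm:main} does not contain the weighted theorem of \cite{BN15}, which allows arithmetic metrics.
\item Theorem \ref{thm:maximal} has no weak type $(1,1)$ version, by Tao's example \cite{Ta15}. At the $L\log L$ endpoint we prove a weak inequality, whereas \cite{BN15} has a strong one for hyperbolic groups.
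\item We prove nothing about groups with infinite Bowen--Margulis measure.
\end{enumerate}

\subsection{A brief sketch}

A {\em gate} of $g$ is a place where the geodesic from $o$ to $go$ follows a long piece of a translate of $\langle\gamma\rangle o$. This is a version of Yang's notion of a barrier \cite{Ya19}. We first deduce from \eqref{eq:growth} that the stretches $w$ between consecutive gates satisfy $\sum|w|e^{-h|w|}<\infty$. This is the analogue of the criterion of Dal'bo, Otal and Peign\'e \cite{DOP00} and of Pit and Schapira \cite{PS18} for finiteness of the Bowen--Margulis measure.

A covering argument on large spheres, adapted from the horospherical one in \cite{BN15}, gives a maximal inequality for $\beta_r*\beta_r$. For free groups Bufetov \cite{Bu02} dominates a sphere of radius $2r$ by a square of this kind. Here that step is unavailable, since the midpoint of a geodesic may be far from the orbit. We instead average over many places to cut the geodesic. The geodesics with long stretches between gates contribute a small multiple of the maximal function itself, and this term can be absorbed.

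For the mean theorem we send $g$ to the function $d(go,\cdot)-r$. Limits of the averages then become equivariant vector-valued measures on a space of horofunctions. We show that these have constant density, by a form of the Hopf argument. It is related to Babillot's proof of mixing \cite{Ba02} and to double ergodicity with coefficients \cite{BF17}; see \cite{Co23} for Hopf arguments in the presence of a contracting element. This step takes the place of the analysis of type and stable type in \cite{BN15}.

Finally, focusing implies that a smoothed average of radius $t+s$ is close in $\ell^1(\Gamma)$ to a sum of boundedly many convolutions. In each of them the left factor is dominated by a ball average of radius about $t$, and the right factor is a smoothed average of radius $s$. The maximal inequality controls the left factors and the mean theorem makes the right factors small. This gives pointwise convergence.

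\medskip
{\bf Organization of the paper}. \S\ref{sec:geometry} contains the geometric estimates, and \S\ref{sec:maximal} proves Theorem \ref{thm:maximal}. Asymptotic invariance of the averages is the subject of \S\ref{sec:invariance}. Theorem \ref{thm:main} is proved in \S\ref{sec:convergence}, and Corollary \ref{cor:examples} in \S\ref{sec:examples}.

{\bf Convention}. The letters $C,c$ denote positive constants which may change from line to line. They never depend on the pmp action. We write $g$ for $go$ when a point of $Z$ is expected. For integers $n\ge0$ we put $S_n=B_n\setminus B_{n-1}$, where $B_r=\emptyset$ for $r<0$.

\section{Contracting elements and volume growth}\label{sec:geometry}

From now until \S\ref{sec:examples} we assume the hypotheses of Theorem \ref{thm:maximal}. We assume SCC only where this is stated.

\subsection{Cones and gates}

Fix a contracting element $\gamma$. Its projection index satisfies $p(\gamma x)=p(x)+1$ and $p(\gamma^n)=n$. Put $p_a(x)=p(a^{-1}x)$ for $a\in\Gamma$.

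\begin{lem}\label{lem:standard}
There are an integer $D\ge1$ and elements $k_1,k_2,k_3\in\Gamma$ such that for all $x,y\in Z$ and $i\in\ZZ$:
\begin{enumerate}
\item[(a)] $|p(x)-p(y)|\le D\,d(x,y)+D$;
\item[(b)] if $p(x)\le i-D$ and $p(y)\ge i+D$, every geodesic from $x$ to $y$ passes within $D$ of $\gamma^i$;
\item[(c)] if $z$ lies on a geodesic from $x$ to $y$, then $p(z)$ is within $D$ of the interval with endpoints $p(x)$ and $p(y)$;
\item[(d)] $|p(k_jx)|\le D$ for at least two of the three indices $j$.
\end{enumerate}
\end{lem}

\begin{proof}
These are standard properties of contracting elements; see \cite[\S2]{Ya19} and \cite{ACT15}. We recall the reasons. Let $A=\langle\gamma\rangle o$. A geodesic from $x$ to $y$ which avoids a fixed neighbourhood of $A$ has bounded projection. Any other geodesic consists of two outer pieces with bounded projections and a middle piece. By the Morse property, the middle piece is at bounded Hausdorff distance from the part of $A$ between $\gamma^{p(x)}$ and $\gamma^{p(y)}$. This gives (a)--(c).

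By properness, the elements $k$ for which some bounded neighbourhoods of $A$ and $kA$ have unbounded intersection form a virtually cyclic subgroup. Take the $k_j^{-1}$ in three distinct cosets of it. If two of the numbers $|p(k_jx)|$ were large, then by (b) a long initial piece of a geodesic from $o$ to $x$ would stay close to two of the sets $k_j^{-1}A$. This gives (d).
\end{proof}

The following stability property is a consequence of (b). For all $L$ and $R$ there is $K$ such that
\begin{equation}\label{eq:stable}
p(x)\le-L,\quad d(x,x')\le R,\quad d(o,x)\ge K\quad\Longrightarrow\quad p(x')\le-L+2D.
\end{equation}
Indeed, otherwise a geodesic from $x$ to $x'$ passes within $D$ of $\gamma^{D-L}$, which bounds $d(o,x)$. The same holds with $-p$ in place of $p$.

For an integer $L\ge D$ define the {\em cones}
$$\cC_L^+=\{g\in\Gamma:p(g)\ge L\},\qquad \cC_L^-=\{g\in\Gamma:p(g)\le-L\},$$
and write $\cC^\pm=\cC_D^\pm$. Let $F_L$ be the set of the elements $\gamma^{\pm(L+D)}k_j$. By (d), for either sign,
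\begin{equation}\label{eq:extension}
\text{for all }y,y'\in\Gamma\text{ there is }k\in F_L\text{ with }ky,\,ky'\in\cC_L^\pm.
\end{equation}
In particular $|\cC_L^\pm\cap B_r|\ge c_Le^{hr}$ for large $r$. By \eqref{eq:growth} there is then an integer $R_L$ such that, for $r\ge R_L$ and a smaller $c_L$,
\begin{equation}\label{eq:density}
|\cC_L^\pm\cap(B_r\setminus B_{r-R_L})|\ge c_Le^{hr},\qquad \sum_{g\in\cC_L^\pm\cap B_r}e^{-h|g|}\ge c_Lr.
\end{equation}
In the other direction, $\sum_{g\in B_r}e^{-h|g|}\le C(r+1)$.

\begin{defn}
Let $L\ge D$. An element $a\in\Gamma$ is an {\em $L$-gate} for the pair $(x,y)$ if $p_a(x)\le-L$ and $p_a(y)\ge L$. An $L$-gate of $g\in\Gamma$ is an $L$-gate for $(e,g)$. A {\em gate} is a $D$-gate.
\end{defn}

By (b), every geodesic from $x$ to $y$ passes within $D$ of each gate for $(x,y)$. We often combine this with the following remark: if $a$ and $a'$ are within $R$ of one geodesic issuing from $o$, then
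\begin{equation}\label{eq:line}
d(a,a')\le\big||a|-|a'|\big|+4R.
\end{equation}

\subsection{Long gaps between gates are rare}

\begin{defn}
Let $R\ge1$ be an integer and $W\subset\Gamma$. An {\em $(R,W)$-marking} of $g$ consists of a unit speed geodesic $\alpha$ from $o$ to $g$, times $0=t_0\le\dots\le t_q=|g|$, and elements $e=a_0,\dots,a_q=g$, such that $d(a_i,\alpha(t_i))\le R$ and $a_{i-1}^{-1}a_i\in W$ for all $i$. The intervals $(t_{i-1},t_i)$ are its {\em gaps}.
\end{defn}

Each gap gives a factorization $g=awb$ with $a=a_{i-1}$ and $w=a_{i-1}^{-1}a_i$. With $j=\lceil t_{i-1}\rceil$ we have
\begin{equation}\label{eq:gap}
\big||w|-(t_i-t_{i-1})\big|\le2R,\qquad |a|\le j+R,\qquad |b|\le|g|-j-|w|+3R+1.
\end{equation}

\begin{prop}\label{prop:gaps}
For every $L\ge D$ there is a set $W\subset\Gamma$ with
\begin{equation}\label{eq:moment}
\sum_{w\in W}(1+|w|)e^{-h|w|}<\infty
\end{equation}
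such that every $g\in\Gamma$ has a $(D,W)$-marking in which $a_1,\dots,a_{q-1}$ are $L$-gates of $g$.
\end{prop}

\begin{proof}
Put $E=D^2+2D$, $L_1=L+E$, $L_2=L_1+E+3D$ and $L_3=L_2+E$. Let $W$ be the set of $w$ having no $L_1$-gate $c$ with $5D<|c|<|w|-5D$.

\medskip\noindent{\bf Step 1: the marking}. Fix a geodesic $\alpha$ from $o$ to $g$. Assign to each $L$-gate of $g$ a time at which $\alpha$ is within $D$ of it. List the gates in the order of these times, and add $a_0=e$ and $a_q=g$.

Suppose that $w=a_{i-1}^{-1}a_i$ has an $L_1$-gate $c$ with $5D<|c|<|w|-5D$, and put $z=a_{i-1}c$. By (a),
$$p_z(\alpha(t_{i-1}))\le-L-D,\qquad p_z(\alpha(t_i))\ge L+D.$$
By (c), $p_z(e)\le-L$ and $p_z(g)\ge L$, so $z$ is an $L$-gate of $g$. By (b), $d(z,\alpha(t))\le D$ for some $t\in[t_{i-1},t_i]$. The bounds on $|c|$ force $t$ to be more than $3D$ from both ends of this interval. The time assigned to $z$ is within $2D$ of $t$, so it lies strictly between $t_{i-1}$ and $t_i$. This is a contradiction. Hence $w\in W$.

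\medskip\noindent{\bf Step 2: gates pass to subsegments}. We claim that for every $R$ there is $K$ with the following property. If $z$ is an $L_2$-gate of $g$, if $x,x'$ are within $R$ of a geodesic $\alpha$ from $o$ to $g$, and if $|x|+K\le|z|\le|x'|-K$, then $z$ is an $L_1$-gate for $(x,x')$.

By (b), $\alpha$ has a point within $D$ of $z\gamma^{D-L_2}$, and $p_z\le-L_2+E$ at that point. For large $K$ it comes after the point of $\alpha$ nearest to $x$. At the latter point $p_z\le-L_2+E+D$, by (c). Now \eqref{eq:stable} gives $p_z(x)\le-L_1$. The argument for $x'$ is symmetric.

\medskip\noindent{\bf Step 3: inserting $w$ in a geodesic}. For each $w\in W$ choose $w'=kwk'$, with $k,k'$ in a fixed finite set, such that
$$p(w')\ge L_3,\qquad p(w'^{-1})\le-L_3.$$
To do this, first use \eqref{eq:extension} to make $p(kw)$ so large that, by (a), $p(kwk')\ge L_3$ for all $k'\in F_{L_3}^{-1}$. Then use \eqref{eq:extension} again to choose $k'$.

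Call $(a,w,b)$ a {\em triple} if $a^{-1}\in\cC^-_{L_3}$, $w\in W$ and $b\in\cC^+_{L_3}$. Its {\em product} is $g=aw'b$. Since $w'$ is a gate of $w'b$, a geodesic from $o$ to $w'b$ passes within $D$ of $w'$. So $p(w'b)\ge L_3-E=L_2$ by (a) and (c), and $a$ is an $L_2$-gate of $g$. Symmetrically, $aw'$ is an $L_2$-gate of $g$. Also $|aw'|\ge|a|+|w'|-2D$, since $a$ is a gate of $aw'$.

Apply Step 2 with $x=ak$ and $x'=akw$. For a sufficiently large constant $K'$, the interval
$$J=[\,|a|+K',\,|aw'|-K'\,]$$
contains no number $|z|$ with $z$ an $L_2$-gate of $g$. Otherwise $c=(ak)^{-1}z$ would be an $L_1$-gate of $w$ with $5D<|c|<|w|-5D$. In proving \eqref{eq:moment} we may discard finitely many $w$, so we assume that $J$ has length at least $(1+|w|)/2$.

\medskip\noindent{\bf Step 4: counting}. Suppose that two triples have the same product $g$ and that their intervals $J$ meet. Then their values of $|a|$ differ by at most $K'$, and so do their values of $|aw'|$. By \eqref{eq:line}, each point of $[0,|g|]$ therefore lies in the intervals of boundedly many triples with product $g$. So the sum of $1+|w|$ over these triples is at most $C(1+|g|)$.

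Now sum $(1+|w|)e^{-h(|a|+|w|+|b|)}$ over all triples with $a,w,b\in B_n$. Using \eqref{eq:density} for the lower bound, we get for large $n$
$$cn^2\sum_{w\in W\cap B_n}(1+|w|)e^{-h|w|}\le C\sum_{g\in B_{3n+C}}(1+|g|)e^{-h|g|}\le Cn^2.$$
This proves \eqref{eq:moment}.
\end{proof}

\begin{cor}\label{cor:window}
For all $L\ge D$ and $\eps>0$ there is $T$ such that, for all $t,r\ge0$, at most $\eps e^{hr}$ elements of $B_r\setminus B_{t+T}$ have no $L$-gate $a$ with $t\le|a|\le t+T$.
\end{cor}

\begin{proof}
Take $T\ge2D$. The marking of such an element has a gap containing $[t+D,t+T-D]$. In \eqref{eq:gap} we then have $|w|\ge T-4D$, and for given $w$ there are at most $|w|+C$ possible values of $j$. By \eqref{eq:growth} the number of these elements is at most
$$Ce^{hr}\sum_{w\in W,\ |w|\ge T-4D}(1+|w|)e^{-h|w|}.$$
The sum tends to zero as $T\to\infty$.
\end{proof}

\section{Maximal inequalities}\label{sec:maximal}

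Put $\lambda_t=e^{-ht}1_{B_t}$ for $t\in\RR$. For $r\ge0$, $\beta_r$ and $\lambda_r$ are comparable. Throughout this section $f\ge0$. Define
$$\bH f=\sup_{n\in\NN}(\lambda_n*\lambda_n)f,\qquad \bA f=\sup_{n\in\NN}\frac1{n+1}\sum_{j=0}^n\lambda_jf.$$

\subsection{Two covering arguments}

For $z$ with $z^{-1}\in\cC^-$ let
$$Q(z,n)=z(\cC^+\cap B_n).$$
Then $z$ is a gate of every element of $Q(z,n)$. By \eqref{eq:line},
\begin{equation}\label{eq:meet}
Q(z,n)\cap Q(z',n')\ne\emptyset\quad\Longrightarrow\quad d(z,z')\le\big||z|-|z'|\big|+4D.
\end{equation}
We pass from $\Gamma$ to $X$ by Calder\'on's transference method, using the functions $F_x(g)=f(g^{-1}x)$.

\begin{prop}\label{prop:H}
The operator $\bH$ is bounded on $L^p$ for $p>1$, and from $L\log L$ to $L^1$.
\end{prop}

\begin{proof}
Fix $N$. Consider the sets $Q(z,n)\subset B_N$ with $0\le n\le N-R_D$ and $N-n-R_D<|z|\le N-n$. For $F:B_N\to[0,\infty)$ let $\mathcal MF(g)$ be the maximum of $e^{-hn}\sum_{Q(z,n)}F$ over those sets which contain $g$, and $0$ if there are none.

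If two of the sets meet and $n'\le n$, then \eqref{eq:meet} gives $Q(z',n')\subset zB_{n+C}$. The latter set has at most $Ce^{hn}$ elements. Selecting disjoint sets greedily in order of decreasing $n$, we obtain
$$|\{\mathcal MF>\eta\}|\le\frac C\eta\sum_{B_N}F.$$
Clearly also $\|\mathcal MF\|_\infty\le C\|F\|_\infty$.

Give $B_N$ the uniform probability measure. The sublinear map which sends $f$ to the function $(g,x)\mapsto\mathcal MF_x(g)$ on $B_N\times X$ is of weak type $(1,1)$ and bounded on $L^\infty$, uniformly in $N$. By interpolation it is bounded on $L^p$ and from $L\log L$ to $L^1$. Since $(g,x)\mapsto(g,gx)$ preserves the measure, the same bounds hold for
$$\Phi(x)=e^{-hN}\sum_{g\in B_N}\mathcal MF_{gx}(g).$$

Fix $n$. By \eqref{eq:density} there are at least $ce^{h(N-n)}$ choices of $z$. By \eqref{eq:meet} each $g$ lies in boundedly many of the corresponding sets. If $g=za$, then $F_{gx}(zb)=f(b^{-1}ax)$. Therefore
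$$\Phi(x)\ge ce^{-2hn}\sum_{a,b\in\cC^+\cap B_n}f(b^{-1}ax).$$
The product $b^{-1}a$ is unchanged when $(a,b)$ is replaced by $(ka,kb)$. So by \eqref{eq:extension} the right side is at least $c(\lambda_{n-R}*\lambda_{n-R})f(x)$ for a fixed integer $R$. Take the maximum over $n$ and let $N\to\infty$.
\end{proof}

\begin{prop}\label{prop:A}
The operator $\bA$ is of weak type $(1,1)$ and is bounded on $L^p$ for $p>1$.
\end{prop}

\begin{proof}
It is bounded on $L^\infty$, so the weak type suffices. Put
$$\bA_nf(x)=\frac1{n+1}\sum_{b\in\cC^+\cap B_n}e^{-h|b|}f(b^{-1}x).$$
By \eqref{eq:extension}, $\bA f$ is bounded by a constant times a finite sum of translates of $\sup_n\bA_nf$. We estimate the latter function.

Fix $N$, $x$ and $\eta$. Let $Y$ be the set of $z\in B_N$ such that $z^{-1}\in\cC^-$ and $\bA_nf(z^{-1}x)>\eta$ for some $n=n_z\le N$. Since $|zb|\le|z|+|b|$, each $z\in Y$ satisfies
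\begin{equation}\label{eq:large}
\eta(n_z+1)e^{-h|z|}\le\sum_{g\in Q(z,n_z)}e^{-h|g|}F_x(g).
\end{equation}
Run through $Y$ in order of increasing $|z|$. Select $z$ if $Q(z,n_z)$ is disjoint from the sets already selected.

For each $z'\in Y$ there is a selected $z$ with $|z|\le|z'|$ whose set meets $Q(z',n_{z'})$. As $z'$ is a gate of an element of $Q(z,n_z)$, we have $|z'|\le|z|+n_z+D$. By \eqref{eq:meet}, $|z^{-1}z'|\le|z'|-|z|+4D$. So the sum of $e^{-h|z'|}$ over all $z'$ attached to a given $z$ is at most
$$Ce^{-h|z|}\sum_{b\in B_{n_z+5D}}e^{-h|b|}\le C(n_z+1)e^{-h|z|}.$$
Together with \eqref{eq:large} this gives
$$\sum_{z\in Y}e^{-h|z|}\le\frac C\eta\sum_{g\in B_{2N}}e^{-h|g|}f(g^{-1}x).$$
Integrate over $x$ and use \eqref{eq:density}. The result is $cN\,m\{\max_{n\le N}\bA_nf>\eta\}\le CN\|f\|_1/\eta$. Now let $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:maximal}}

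Fix $R$ and a set $W$ satisfying \eqref{eq:moment}, together with an $(R,W)$-marking of every element. These exist by Proposition \ref{prop:gaps}. Let $T\ge5R+1$ be an integer, and call a gap {\em long} if its length exceeds $T$. Call $g\in S_n$ {\em bad} if its long gaps have total length more than $n/10$, and {\em good} otherwise. Write
$$e^{-hn}1_{S_n}=s_n^{\rm good}+s_n^{\rm bad}$$
accordingly. For an integer $N$ put $\M_Nf=\sup_{t\le N}\lambda_tf$. Summing a geometric series gives
\begin{equation}\label{eq:split}
\M_Nf\le C\max_{n\le N}\big(s_n^{\rm good}f+s_n^{\rm bad}f\big).
\end{equation}

\medskip\noindent{\bf Good elements}. If $g\in S_n$ is good, at most $n/10$ integers in $[0,n]$ are at distance more than $T$ from all the times $t_i$. So for at least $(n+1)/4$ integers $j\in[0,n/2]$, both $n-2j$ and $n-j$ are within $T$ of marked times. Put $T'=2T+2R$. Cutting $g$ at the two marked elements shows that $g\in B_{n-2j+T'}B_{j+T'}B_{j+T'}$ for each such $j$. Hence
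$$s_n^{\rm good}\le\frac{C_T}{n+1}\sum_{0\le j\le n/2}\lambda_{n-2j+T'}*\lambda_{j+T'}*\lambda_{j+T'},$$
and therefore
\begin{equation}\label{eq:good}
s_n^{\rm good}f\le C_T\,\bA(\bH f).
\end{equation}

\medskip\noindent{\bf Bad elements}. Let $W_T=\{w\in W:|w|\ge T-2R\}$, and let $\omega_T(w)=(1+|w|)e^{-h|w|}1_{W_T}(w)$. For a bad $g\in S_n$, the sum of $|w|+2R$ over its long gaps exceeds $n/10$. Distinct long gaps have distinct values of $j$ in \eqref{eq:gap}. Thus
$$s_n^{\rm bad}\le\frac Cn\sum_{j=0}^n\sum_{w}\omega_T(w)\,\lambda_{j+R}*\delta_w*\lambda_{n-j-|w|+3R+1},$$
with $C$ independent of $T$. The last index is at most $n$, by the choice of $T$. So for $n\le N$,
\begin{equation}\label{eq:bad}
s_n^{\rm bad}f\le C\,\bA(\omega_T\M_Nf).
\end{equation}

Combining \eqref{eq:split}--\eqref{eq:bad} with Propositions \ref{prop:H} and \ref{prop:A}, we get
$$\|\M_Nf\|_p\le C_{p,T}\|f\|_p+C_p\|\omega_T\|_{\ell^1}\|\M_Nf\|_p.$$
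By \eqref{eq:moment} we can choose $T$ with $C_p\|\omega_T\|_{\ell^1}\le1/2$. Since $\|\M_Nf\|_p$ is finite, it is at most $2C_{p,T}\|f\|_p$. Letting $N\to\infty$ proves the strong $L^p$ inequality.

\medskip\noindent{\bf The SCC case}. Suppose that $\cO_{R'}$ has growth rate less than $h$. On a geodesic from $o$ to $g$, consider the closed set of times at which the distance to $\Gamma o$ is at most $R'$. Mark $0$, $|g|$ and the endpoints of the complementary intervals of length more than $1$. Add further times from the closed set until all other gaps have length at most $2$. This gives $(R,W)$-markings with a fixed integer $R\ge R'$ and $W=\cO_{R'}\cup B_{2R+2}$. Use these markings in the argument above. For some $\theta>0$,
$$\eps_T:=\sum_{w\in W_T}e^{-(h-\theta)|w|}\longrightarrow0\qquad(T\to\infty).$$

A bad $g\in S_n$ with $k$ long gaps, $1\le k\le n$, factors as $b_0w_1b_1\cdots w_kb_k$ with $w_i\in W_T$. Let $n_0,\dots,n_k$ be the integer parts of the lengths of the intervals complementary to the long gaps. Then
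$$|b_i|\le n_i+2R+1,\qquad \sum n_i+\sum|w_i|\le n+2Rk,\qquad \sum|w_i|\ge\frac n{10}-2Rk.$$
Since $\sum n_i\le n$, there are at most $(3n)^{k+1}/k!$ sequences $(n_i)$. Given $(n_i)$ and $(w_i)$, there are at most $C^{k+1}e^{hn}\prod_ie^{-h|w_i|}$ elements $g$. Hence, with $C$ independent of $T$,
$$\|s_n^{\rm bad}\|_{\ell^1}\le e^{-\theta n/10}\sum_{k\ge1}\frac{(Cn)^{k+1}\eps_T^k}{k!}\le Cn\exp\big(-\theta n/10+C\eps_Tn\big).$$
For large $T$ this is summable in $n$. Then
$$\M_\beta f\le C\,\bA(\bH f)+C\sum_ns_n^{\rm bad}f.$$
The second term has $L^1$ norm at most $C\|f\|_1$. The first satisfies the weak $L\log L$ inequality by Propositions \ref{prop:H} and \ref{prop:A}. \qed

\section{Asymptotic invariance}\label{sec:invariance}

In this section and the next we assume the hypotheses of Theorem \ref{thm:main}. The element $\gamma$ is now an arbitrary focusing element.

\subsection{Horofunctions and the conformal measure}

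For $g\in\Gamma$ let $d_g$ be the function $x\mapsto d(g,x)$ on $\Gamma$, and let $\xi_g=d_g-|g|$. Let $\Omega$ be the closure of $\{\xi_g\}$ under pointwise convergence. It is a compact metrizable space of $1$-Lipschitz functions vanishing at $e$. Let
$$\cH=\{\xi+r:\xi\in\Omega,\ r\in\RR\}\cong\Omega\times\RR.$$
The group acts on $\cH$ by $(au)(x)=u(a^{-1}x)$, and this action commutes with the addition of constants. The induced action on $\Omega$ is $a\cdot\xi=a\xi-\xi(a^{-1})$. We have $ad_g=d_{ag}$ and $a\cdot\xi_g=\xi_{ag}$.

Following Patterson, let $\nu$ be a weak limit of a subsequence of the measures
$$\nu_N=\frac1N\sum_{g\in B_N}e^{-h|g|}\delta_{\xi_g}.$$
By \eqref{eq:growth} it is finite and nonzero. We have $|ag|=|g|+\xi_g(a^{-1})$, and the sum of $e^{-h|g|}$ over the symmetric difference of $aB_N$ and $B_N$ is bounded in $N$. Hence
\begin{equation}\label{eq:conformal}
\int F(a\cdot\xi)e^{-h\xi(a^{-1})}\,d\nu(\xi)=\int F\,d\nu.
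\end{equation}
Equivalently, the measure $\hat\nu=\nu\times e^{hr}dr$ on $\cH$ is $\Gamma$-invariant. The space $(\cH,\hat\nu)$ is the Maharam extension of $(\Omega,\nu)$.

\begin{lem}\label{lem:separate}
There is an integer $D_1$ such that, for every $i$, the sets $\{\xi_b:p(b)\le i\}$ and $\{\xi_b:p(b)\ge i+D_1\}$ have disjoint closures.
\end{lem}

\begin{proof}
Choose $j\ge D$ with $|\gamma^j|\ge2D+1$. Put $D_1=j+2D$, $x=\gamma^{i+D}$ and $x'=\gamma^{i+D+j}$. If $p(b)\le i$, a geodesic from $b$ to $x'$ passes within $D$ of $x$, so $\xi_b(x')-\xi_b(x)\ge1$. If $p(b)\ge i+D_1$, a geodesic from $x$ to $b$ passes within $D$ of $x'$, so $\xi_b(x')-\xi_b(x)\le-1$.
\end{proof}

The {\em shadow} $\Sh_R(a)$ is the set of $g\in\Gamma$ such that every geodesic from $o$ to $g$ passes within $R$ of $a$. By \eqref{eq:line}, the shadows $\Sh_R(a)$ with $a\in S_n$ have overlap bounded independently of $n$. Focusing implies that most of them are small.

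\begin{lem}\label{lem:small}
Let $R,\eps>0$ and let $P\subset\Gamma$ be finite. For all but $o(e^{hn})$ elements $a\in B_n$,
$$|\xi_g(x)-\xi_a(x)|\le\eps\qquad\text{for all }g\in\Sh_R(a),\ x\in P.$$
\end{lem}

\begin{proof}
Let $L_0\ge D$ be given by \eqref{eq:focus} for $\eps$, and take $L\ge L_0+DR+2D$. Fix a large $K$. By Corollary \ref{cor:window}, all but $o(e^{hn})$ elements $a\in B_n$ have an $L$-gate $z$ with $|z|\ge K$. By \eqref{eq:stable}, $p_z\le-L_0$ on $P\cup\{e\}$. By Lemma \ref{lem:standard}(a),(c), $p_z(g)\ge L_0$ for every $g\in\Sh_R(a)$. Apply \eqref{eq:focus} to the translates by $z^{-1}$ of $x,e,g,a$.
\end{proof}

\begin{lem}\label{lem:dominate}
There is $C$ such that every continuous $F\ge0$ on $\Omega$ satisfies
$$\limsup_{r\to\infty}e^{-hr}\sum_{a\in B_r}F(\xi_a)\le C\int F\,d\nu.$$
\end{lem}

\begin{proof}
Given $a$, choose $k\in F_D$ with $ka^{-1}\in\cC^-$. Then $ak^{-1}$ is a gate of each element of $ak^{-1}\cC^+$. So this set lies in $\Sh_R(a)$ for a fixed $R$. By \eqref{eq:density},
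$$\liminf_{N\to\infty}\frac1N\sum_{g\in\Sh_R(a)\cap B_N}e^{-h|g|}\ge ce^{-h|a|}.$$
The bounded overlap of the shadows now gives
$$e^{-hn}\sum_{a\in S_n}\ \inf_{g\in\Sh_R(a)}F(\xi_g)\le C\int F\,d\nu.$$
By Lemma \ref{lem:small}, replacing each infimum by $F(\xi_a)$ changes the left side by $o(1)$. This proves the estimate for $S_n$, and summing a geometric series proves it for balls.
\end{proof}

\subsection{The key geometric argument}

\begin{prop}\label{prop:rigid}
Let $\Gamma$ act unitarily on a separable Hilbert space $V$. Let $\Xi:\cH\to V$ be bounded and measurable, with $\|\Xi(u+r)-\Xi(u)\|\le C|r|$ for all $u$ and $r$. Suppose that $\Xi(au)=a\,\Xi(u)$ for all $a\in\Gamma$ and $\hat\nu$-a.e.\ $u$. Then $\Xi$ is $\hat\nu$-a.e.\ equal to a single invariant vector.
\end{prop}

\begin{proof}
By continuity in $r$, equivariance holds at $\xi+r$ for $\nu$-a.e.\ $\xi$ and all $r$. Let $K$ be the closure of $\{\xi_b:|p(b)|\le D\}$. By Lemma \ref{lem:standard}(d), each point of $\Omega$ lies in at least two of the sets $K_j=k_j^{-1}\cdot K$.

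Let $U$ be the complement of the closure of $\{\xi_b:|p(b)|\ge D+1+D_1\}$. It is open, and by Lemma \ref{lem:separate} it contains $K$ and $\gamma\cdot K$. Put $L_1=3D+1+D_1$ and $Y=\cC^+_{L_1}\cup\cC^-_{L_1}$. By Lemma \ref{lem:standard}(b) there is $R_0$ such that, for $y\in Y$ and $\xi_b\in U$, every geodesic from $y$ to $b$ passes within $R_0$ of $o$. Consequently, for $y\in Y$,
\begin{equation}\label{eq:transverse}
\xi_g\in y^{-1}\cdot U\ \Longrightarrow\ g\in\Sh_{R_0}(y^{-1}),\qquad\text{and}\qquad |y|-2R_0\le\xi(y)\le|y|\quad(\xi\in U).
\end{equation}

\medskip\noindent{\bf Step 1}. The function $\xi-\xi(y)+r$ is the element of $\cH$ over $\xi$ which takes the value $r$ at $y$. We claim that $\Xi$ is nearly constant on these functions for most $y$. Precisely, for each $r$,
\begin{equation}\label{eq:constant}
\lim_{n\to\infty}e^{-hn}\sum_{y\in Y\cap S_n}\ \inf_{v\in V}\int_U\|\Xi(\xi-\xi(y)+r)-v\|\,d\nu(\xi)=0.
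\end{equation}
For $F\in L^1(\nu;V)$ put
$$q(F)=\limsup_{n\to\infty}e^{-hn}\sum_{y\in Y\cap S_n}\ \inf_{v\in V}\int_U\|F(y^{-1}\cdot\xi)-v\|\,d\nu(\xi).$$
Since $y^{-1}(\xi-\xi(y)+r)=y^{-1}\cdot\xi+r$, equivariance turns the claim into $q(F)=0$ for $F(\xi)=\Xi(\xi+r)$.

The functional $q$ is a seminorm. By \eqref{eq:conformal} and the inequality $\xi(y)\le n$,
$$e^{-hn}\int_U\|F(y^{-1}\cdot\xi)\|\,d\nu(\xi)\le\int_{y^{-1}\cdot U}\|F\|\,d\nu.$$
The sets $y^{-1}\cdot U$ are open and the points $\xi_g$ are dense. So by \eqref{eq:transverse} these sets have bounded overlap as $y$ ranges over $Y\cap S_n$. Hence $q(F)\le C\|F\|_1$. For continuous $F$, Lemma \ref{lem:small} and \eqref{eq:transverse} give $q(F)=0$. Continuous functions are dense, so $q=0$.

\medskip\noindent{\bf Step 2}. Write $\ell=\ell(\gamma)$. There are numbers $\eps_L\to0$ such that
\begin{equation}\label{eq:shift}
|\xi(y)-\xi(\gamma^{-1}y)\mp\ell|\le\eps_L\qquad(\xi\in K,\ y\in\cC_L^\pm).
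\end{equation}
It is enough to check this for $\xi=\xi_b$ with $|p(b)|\le D$. Then $\xi(y)-\xi(\gamma^{-1}y)=d(b,y)-d(\gamma b,y)$. Let $y\in\cC_L^+$. By \eqref{eq:focus}, translated by $\gamma^{\lfloor L/2\rfloor}$, this difference changes by at most $\eps_L$ when $y$ is replaced by any $\gamma^n$ with $n\ge L$. It then equals $d(b,\gamma^n)-d(b,\gamma^{n-1})$, whose Ces\`aro limit in $n$ is $\ell$. For $y\in\cC_L^-$ we use $\gamma^{-n}$ and obtain $-\ell$.

Define $\Delta_\pm(u)=\|\Xi(u)-\Xi(\gamma u\pm\ell)\|$. We claim that for every $R$,
\begin{equation}\label{eq:deep}
\lim_{n\to\infty}\int_{-n-R}^{-n+R}\int_K\Delta_\pm(\xi+r)\,d\nu(\xi)\,dr=0.
\end{equation}
Fix $L\ge L_1$. Let $\xi\in K$, $y\in\cC_L^\pm$ and $u=\xi-\xi(y)+r$. The function over $\gamma\cdot\xi$ with value $r$ at $y$ is
$$\gamma u+\xi(y)-\xi(\gamma^{-1}y).$$
By \eqref{eq:shift} it differs from $\gamma u\pm\ell$ by a constant of size at most $\eps_L$. Both $\xi$ and $\gamma\cdot\xi$ lie in $U$, and $\gamma$ distorts $\nu$ by a bounded factor. So \eqref{eq:constant} and the Lipschitz bound give, for each $r$,
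$$\lim_{n\to\infty}e^{-hn}\sum_{y\in\cC_L^\pm\cap(B_n\setminus B_{n-R_L})}\int_K\big(\Delta_\pm(\xi-\xi(y)+r)-C\eps_L\big)^+\,d\nu(\xi)=0.$$
Here $C$ is the Lipschitz constant of $\Xi$.

Integrate over $|r|\le R+R_L+2R_0$, using dominated convergence. By \eqref{eq:transverse}, $r-\xi(y)$ then covers $[-n-R,-n+R]$ for each $y$ and $\xi$ in the sum. By \eqref{eq:density} there are at least $c_Le^{hn}$ values of $y$. So the upper limit in \eqref{eq:deep} is at most $2R\,\nu(K)\,C\eps_L$. Letting $L\to\infty$ proves \eqref{eq:deep}.

\medskip\noindent{\bf Step 3}. We show that the bounded function
$$\Delta(u)=\|\Xi(u+\ell)-\Xi(u-\ell)\|$$
vanishes a.e. It is $\Gamma$-invariant, and $\Delta(u)=\Delta(\gamma u)\le\Delta_+(u)+\Delta_-(u)$. The sets $K_j$ cover $\Omega$, and $k_j$ changes the coordinate $u(e)$ by at most $|k_j|$. So \eqref{eq:deep} and the invariance of $\hat\nu$ imply that for every $R'$,
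\begin{equation}\label{eq:deep2}
\lim_{n\to\infty}e^{hn}\int_{\Omega\times[-n-R',-n+R']}\Delta\,d\hat\nu=0.
\end{equation}

Fix $R,\eps>0$, and take $T$ from Corollary \ref{cor:window} with $L=D$. Let $\Omega_n$ be the closed set of $\xi$ for which there is $a$ with $n\le|a|\le n+T$ and $\xi(a)\le-|a|+2D$. It contains $\xi_g$ whenever $g$ has a gate in this range. Its complement is open, so $\nu(\Omega\setminus\Omega_n)\le C\eps$.

If $u\in\Omega_n\times[-R,R]$, then for a suitable $a\in B_{n+T}$ the coordinate $(a^{-1}u)(e)=u(a)$ is within $R'=R+T+2D$ of $-n$. By invariance,
$$\int_{\Omega_n\times[-R,R]}\Delta\,d\hat\nu\le|B_{n+T}|\int_{\Omega\times[-n-R',-n+R']}\Delta\,d\hat\nu.$$
The right side tends to zero by \eqref{eq:deep2}. Since $\eps$ and $R$ are arbitrary, $\Delta=0$ a.e.

\medskip\noindent{\bf Step 4}. We have shown that for a.e.\ $\xi$ the continuous function $r\mapsto\Xi(\xi+r)$ has period $2\ell(\gamma)$, for every focusing $\gamma$. These periods generate a dense subgroup of $\RR$. So $\Xi$ depends only on $\xi$.

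Now \eqref{eq:constant} and \eqref{eq:density} show that $\Xi$ is a.e.\ constant on $U$. By equivariance it is a.e.\ constant on each $K_j$. The sets $K_j$ are translates of one another and cover $\Omega$, so each has positive measure. Each is contained in the union of the other two, and so meets one of them in positive measure. It follows that the three constants agree. Their common value is invariant, by equivariance.
\end{proof}

\subsection{Proof of asymptotic invariance}

For $\Psi\in C_c(\cH)$ and $t\in\RR$, define a finitely supported function on $\Gamma$ by
$$\Lambda_t(\Psi)(g)=e^{-ht}\Psi(d_g-t).$$
These are smoothed shell averages with a weight depending on the direction. If $\Psi(\xi+r)=F(\xi)\psi(r)$, which we write as $\Psi=F\otimes\psi$, then $\Lambda_t(\Psi)(g)=e^{-ht}F(\xi_g)\psi(|g|-t)$.

\begin{thm}\label{thm:invariance}
Let $v$ be a vector in a unitary representation $V$ of $\Gamma$. For all $\Psi\in C_c(\cH)$, $\tau\in\RR$ and $a\in\Gamma$,
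$$\lim_{t\to\infty}\|\Lambda_{t+\tau}(\Psi)v-\Lambda_t(\Psi)v\|=0,\qquad\lim_{t\to\infty}\|a\Lambda_t(\Psi)v-\Lambda_t(\Psi)v\|=0.$$
Moreover, every vague limit point as $t\to\infty$ of the measures $e^{-ht}\sum_g\delta_{|g|-t}$ on $\RR$ has the form $\kappa\,e^{hr}dr$, with $\kappa$ between two fixed positive constants.
\end{thm}

\begin{proof}
Let $t_n\to\infty$, and fix a nonprincipal ultrafilter on $\NN$. The bounded sequence $(\Lambda_{t_n}(\Psi)v)_n$ defines a vector $\bm(\Psi)$ in the ultrapower of $V$. These vectors span a separable invariant subspace, and $a\,\bm(\Psi)=\bm(\Psi\circ a^{-1})$.

Fix $\varphi\in C^1_c(\RR)$. By Lemma \ref{lem:dominate}, the maps
$$F\longmapsto e^{-hr}\,\bm\big(F\otimes\varphi(\cdot-r)\big)$$
extend to operators on $L^1(\nu)$ with norms bounded uniformly in $r$. By the same lemma they depend on $r$ in a Lipschitz manner, in operator norm. A Hilbert space has the Radon--Nikod\'ym property, so each of these operators is integration against a bounded vector-valued density $\xi\mapsto\Xi(\xi+r)$. Choose the densities for rational $r$, modify them on a null set, and extend by continuity. We obtain a bounded measurable $\Xi$ which is uniformly Lipschitz in $r$.

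Put $(\Psi*\varphi)(u)=\int\Psi(u-r)\varphi(r)\,dr$. Then
$$\bm(\Psi*\varphi)=\int\Psi\,\Xi\,d\hat\nu.$$
This holds first for $\Psi=F\otimes\psi$, and then for all $\Psi\in C_c(\cH)$ by approximation. Convolution commutes with the action of $\Gamma$, and $\hat\nu$ is invariant, so $\Xi$ is equivariant. By Proposition \ref{prop:rigid}, $\Xi$ is a.e.\ equal to an invariant vector. Letting $\varphi$ run through an approximate identity, we find an invariant vector $v_0$ with
$$\bm(\Psi)=\Big(\int\Psi\,d\hat\nu\Big)v_0\qquad\text{for all }\Psi.$$

In particular $\bm(\Psi)$ is invariant and $e^{-h\tau}\bm(\Psi(\cdot-\tau))=\bm(\Psi)$. Since $\Lambda_{t+\tau}(\Psi)=e^{-h\tau}\Lambda_t(\Psi(\cdot-\tau))$, both norms in the statement tend to zero along the ultrafilter. The sequence $t_n$ was arbitrary, so both limits are zero.

For the last assertion take the trivial representation and $\Psi=1\otimes\psi$. The bounds on $\kappa$ follow from \eqref{eq:growth}, applied to a sufficiently wide shell.
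\end{proof}

\section{Mean and pointwise convergence}\label{sec:convergence}

\subsection{Factoring the averages}

The next proposition is a substitute for a semigroup law. The functions $\Psi_i$ in it depend on neither $s$ nor $t$.

\begin{prop}\label{prop:factor}
Let $\Psi\in C_c(\cH)$ and $\eps>0$. There are $\Psi_1,\dots,\Psi_q\in C_c(\cH)$, numbers $T$ and $t_0$, and functions $\alpha_{t,i}$ on $\Gamma$ with $0\le\alpha_{t,i}\le e^{hT}\lambda_{t+T}$, such that for all $s,t\ge t_0$,
$$\Big\|\Lambda_{t+s}(\Psi)-\sum_{i=1}^q\alpha_{t,i}*\Lambda_s(\Psi_i)\Big\|_{\ell^1}\le\eps.$$
\end{prop}

\begin{proof}
Let $\Psi$ be supported in $\Omega\times[-R,R]$, and let $\eta>0$ be small. By uniform continuity there are a finite set $P\subset\Gamma$ containing $e$ and a number $0<\kappa\le1$ such that $|\Psi(u)-\Psi(u')|\le\eta$ whenever $|u-u'|\le\kappa$ on $P$.

Let $L_0\ge D$ be given by \eqref{eq:focus} for $\kappa/2$, and put $L=L_0+2D$. By Lemma \ref{lem:separate} there is a continuous $\chi:\Omega\to[0,1]$ with $\chi(\xi_b)=0$ when $p(b)\le L$ and $\chi(\xi_b)=1$ when $p(b)\ge L+D_1$. Take $T$ from Corollary \ref{cor:window} for $L+D_1$ and $\eta$.

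\medskip\noindent{\bf Distributing an element among its gates}. Let
$$G_t=\{a:\ a^{-1}\in\cC_L^-,\ t\le|a|\le t+T\}.$$
For $a\in G_t$ and $g\in\Gamma$ put
$$\theta_a(g)=\frac{\chi(\xi_{a^{-1}g})}{\max\big\{1,\ \sum_{a'\in G_t}\chi(\xi_{a'^{-1}g})\big\}}.$$
Then $\sum_a\theta_a(g)\le1$, with equality if $g$ has an $(L+D_1)$-gate $a$ with $t\le|a|\le t+T$.

If $\theta_a(g)>0$, then $a$ is an $L$-gate of $g$. By \eqref{eq:line}, every $a'$ contributing to the denominator then lies in $aB_{T+4D}$. Hence $\theta_a(ab)=\Theta_E(\xi_b)$, where
$$E=a^{-1}G_t\cap B_{T+4D},\qquad\Theta_E(\xi)=\frac{\chi(\xi)}{\max\big\{1,\ \sum_{z\in E}\chi(z^{-1}\cdot\xi)\big\}}.$$
There are finitely many possibilities for $E$, and each $\Theta_E$ is continuous.

\medskip\noindent{\bf Splitting the distance at a gate}. Suppose that $\theta_a(ab)>0$. For large $t$, \eqref{eq:stable} gives $p(a^{-1}x)\le-L_0$ for all $x\in P$. Apply \eqref{eq:focus} to $a^{-1}x,\gamma^{-L},b,\gamma^L$. It shows that on $P$ the function $d_{ab}-t-s$ is within $\kappa/2$ of
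$$u_a+d_b(\gamma^{-L})-s,\qquad\text{where}\quad u_a=d_{a\gamma^L}-|\gamma^{2L}|-t\in\cH.$$
The numbers $u_a(e)$ are bounded independently of $t$ and $a\in G_t$. So there is a fixed finite subset of $\cH$ which contains, for each such $t$ and $a$, an element $u'$ with $|u'-u_a|\le\kappa/2$ on $P$.

Index the finitely many pairs $(E,u')$ by $i=1,\dots,q$, and let $i(a)$ be the index of the pair attached to $a$. For the pair with index $i$ and for $u=\xi+r\in\cH$, define
$$\Psi_i(u)=\Theta_E(\xi)\,\Psi\big(u'+u(\gamma^{-L})\big).$$
This function is continuous and compactly supported. By construction,
\begin{equation}\label{eq:approx}
\big|\theta_a(g)\Psi(d_g-t-s)-\Psi_{i(a)}(d_{a^{-1}g}-s)\big|\le\eta\,\theta_a(g).
\end{equation}
Both terms on the left vanish unless $\big||g|-t-s\big|\le R+1$.

Let $\alpha_{t,i}$ be $e^{-ht}$ times the indicator of $\{a\in G_t:i(a)=i\}$. Sum \eqref{eq:approx} over $a$ and $g$, and multiply by $e^{-h(t+s)}$. This shows that $\sum_i\alpha_{t,i}*\Lambda_s(\Psi_i)$ is within $Ce^{hR}\eta$ in $\ell^1$ of the pointwise product $(\sum_a\theta_a)\Lambda_{t+s}(\Psi)$. For $s>T+R$, Corollary \ref{cor:window} shows that this product is within $e^{hR}\|\Psi\|_\infty\eta$ of $\Lambda_{t+s}(\Psi)$. The constants do not depend on $\eta$, so the proposition follows.
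\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\noindent{\bf Mean convergence of the smoothed averages}. Let $V$ be a unitary representation with no nonzero invariant vector, and let $v\in V$ be a unit vector. We claim that
\begin{equation}\label{eq:mean}
\lim_{t\to\infty}\|\Lambda_t(\Psi)v\|=0\qquad\text{for all }\Psi\in C_c(\cH).
\end{equation}
By Theorem \ref{thm:invariance}, every weak limit point of $\Lambda_t(\Psi)v$ is invariant. So $\Lambda_t(\Psi)v\to0$ weakly, for every $\Psi$.

Fix $\Psi$ and $\eps$, and apply Proposition \ref{prop:factor}. The vector $(\Lambda_s(\Psi_i)v)_{i\le q}$ tends weakly to zero in $V^q$. By Mazur's lemma there are finitely many $s_j\ge t_0$ and convex weights $c_j$ for which all the vectors $\sum_jc_j\Lambda_{s_j}(\Psi_i)v$ are as small as we please. The functions $\alpha_{t,i}$ are bounded in $\ell^1$ and do not depend on $s$. So we can arrange that
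$$\Big\|\sum_jc_j\Lambda_{t+s_j}(\Psi)v\Big\|\le2\eps\qquad\text{for all }t\ge t_0.$$
By Theorem \ref{thm:invariance}, $\Lambda_{t+s_j}(\Psi)v-\Lambda_t(\Psi)v\to0$ for each $j$. Hence $\limsup_t\|\Lambda_t(\Psi)v\|\le2\eps$, which proves \eqref{eq:mean}.

\medskip\noindent{\bf Pointwise convergence of the smoothed averages}. Let $f\in L^\infty(X,m)$ satisfy $\E[f|\Gamma]=0$. Fix $\Psi$ and $\eps$. For each $s\ge t_0$, Proposition \ref{prop:factor} gives, almost everywhere,
$$\limsup_{t\to\infty}|\Lambda_t(\Psi)f|\le\eps\|f\|_\infty+Ce^{hT}\sum_{i=1}^q\M_\beta\big(\Lambda_s(\Psi_i)f\big).$$
By Theorem \ref{thm:maximal} and \eqref{eq:mean}, the sum tends to zero in $L^2$ as $s\to\infty$. Since $\eps$ is arbitrary,
\begin{equation}\label{eq:pointwise}
\Lambda_t(\Psi)f\to0\quad\text{almost everywhere}.
\end{equation}

\medskip\noindent{\bf Removing the smoothing}. Let $I=(-\infty,0]$ in the case of balls and $I=(-a,a]$ in the case of shells. Then $\zeta_r$ is the normalization of
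$$\zeta'_r(g)=e^{-hr}1_I(|g|-r).$$
By the last assertion of Theorem \ref{thm:invariance}, the mass of $\zeta_r'$ is bounded below for large $r$. By the same assertion and \eqref{eq:growth}, for every $\eps>0$ there is $\psi\in C_c(\RR)$ with
$$\limsup_{r\to\infty}\|\zeta'_r-\Lambda_r(1\otimes\psi)\|_{\ell^1}\le\eps.$$
So \eqref{eq:mean} and \eqref{eq:pointwise} hold with $\zeta_r$ in place of $\Lambda_t(\Psi)$. As $\zeta_r$ fixes invariant vectors, this proves part 1. It also proves that $\zeta_rf\to\E[f|\Gamma]$ a.e.\ for every bounded $f$.

Bounded functions are dense in $L^p$ for $p<\infty$ and in $L\log L$. For large $r$ we have $\sigma_{r,a}\le C\beta_{r+a}$. Parts 2 and 3 therefore follow from Theorem \ref{thm:maximal} and the Banach principle. \qed

\section{Proof of Corollary \ref{cor:examples}}\label{sec:examples}

We verify the hypotheses of Theorem \ref{thm:main}. We use Yang's theorem that a proper SCC action of a non-elementary group with a contracting element has purely exponential growth \cite{Ya19}.

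\subsection{Spaces of nonpositive curvature}

In a proper $CAT(0)$ space, rank one isometries are contracting \cite{BF09}. This includes all loxodromic isometries of a proper $CAT(-1)$ space.

\begin{lem}
In a proper $CAT(0)$ space every contracting element is focusing.
\end{lem}

\begin{proof}
Let $N$ be the closed ball of radius $D$ about $o$. By Lemma \ref{lem:standard}(b), if $p(y)\to+\infty$ then $y$ converges in the visual compactification to the attracting point of $\gamma$. Hence $d(\cdot,y)-d(o,y)$ converges uniformly on $N$ to the Busemann function of that point \cite[II.8.13]{BH99}. So if $p(y),p(y')\ge L$ and $L$ is large, the function $d(\cdot,y)-d(\cdot,y')$ is within $\eps/2$ of a constant on $N$.

If $p(x)\le-L$, then $d(x,y)=\min_{z\in N}\big(d(x,z)+d(z,y)\big)$, and likewise for $y'$. So $d(x,y)-d(x,y')$ is within $\eps/2$ of the same constant. This holds for $x'$ too, which gives \eqref{eq:focus}.
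\end{proof}

In case 1, purely exponential growth follows from Roblin's counting theorem \cite[Chapter 4]{Ro03}, and non-arithmeticity is assumed.

In case 2, the critical exponent of each parabolic subgroup is smaller than that of $\Gamma$ \cite{DOP00}. So the action is SCC \cite{Ya19}. The length spectrum of a non-elementary group of isometries of a rank one symmetric space is non-arithmetic \cite{Ki06}.

In case 3 the action is cocompact, and hence SCC. The number of parallel classes of oriented closed geodesics of length at most $t$ is asymptotic to $e^{ht}/(ht)$ \cite{Ri22}. The classes which are not of rank one form a vanishing proportion of these \cite{Kn98}. So the rank one closed geodesics obey the same asymptotic, and their lengths cannot lie in a discrete subgroup of $\RR$.

\subsection{Teichm\"uller space}

The action of the mapping class group is proper, and pseudo-Anosov elements are contracting \cite{Mi96}. The growth is purely exponential \cite{ABEM12}. The action is SCC by the estimates of Eskin, Mirzakhani and Rafi \cite{EMR19}; see \cite{ACT15,Ya19}.

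Every pseudo-Anosov element $\gamma$ is focusing. This follows from the property which Choi and Kim call squeezing \cite{CK25}, and we include the short argument. Let $p(x_n)\to-\infty$ and $p(y_n)\to+\infty$. By Lemma \ref{lem:standard}(b), the geodesics from $x_n$ to $y_n$ subconverge to a Teichm\"uller line $\alpha$ passing within $D$ of every $\gamma^io$.

Let $F$ and $F'$ be the measured foliations whose extremal lengths tend to zero in the forward direction of the axis of $\gamma$ and of $\alpha$, respectively. A bounded displacement changes extremal length by a bounded factor. So both extremal lengths tend to zero along $\gamma^io$ as $i\to+\infty$. The inequality $i(F,F')^2\le{\rm Ext}(F)\,{\rm Ext}(F')$ for the intersection number gives $i(F,F')=0$. Since $F$ is arational and uniquely ergodic, $F'$ is a multiple of $F$. The same holds in the backward direction. A Teichm\"uller line is determined by its two projective foliations \cite{GM91}, so $\alpha$ is the axis.

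It follows that for a fixed point $z$ of the axis, $d(x_n,y_n)-d(x_n,z)-d(z,y_n)\to0$. This implies \eqref{eq:focus}.

Finally, the Dehn twists about two filling curves generate a group which acts on a Teichm\"uller disc as a non-elementary Fuchsian group, and its hyperbolic elements are pseudo-Anosov \cite{Th88}. Their translation lengths generate a dense subgroup of $\RR$ by \cite{Ki06}. This proves case 4.

\subsection{Hyperbolic groups}

In case 5 let $Z$ be the injective hull of $(\Gamma,d)$. It is a geodesic Gromov hyperbolic space containing $\Gamma$ isometrically, and the action of $\Gamma$ extends to it \cite{La13}. Elements of infinite order are loxodromic, and hence contracting. Since $d$ is uniformly quasi-geodesic, the orbit is quasiconvex. So $\cO_R$ is finite for large $R$, and the action is SCC. The growth is purely exponential by \cite[\S3.2]{BN15}.

The left side of \eqref{eq:focus} equals
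$$2\,\big|(x|y)_e+(x'|y')_e-(x|y')_e-(x'|y)_e\big|.$$
As $L\to\infty$, all four Gromov products converge to the Gromov product of the two fixed points of $\gamma$. Thus every element of infinite order is focusing. \qed

\end{document}
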